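# Signed triangles determine the total variation distance between high-dimensional random geometric graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G(n,p,d)$ be the random geometric graph on $\mathbb S^{d-1}$, and regard the Erdős–Rényi graph as the case $d=\infty$. We compute the total variation distance between $G(n,p,d)$ and $G(n,p,d')$ up to a factor $1+o(1)$, and show that counting signed triangles attains it. For $p\le1/2$ the formula holds for all $d<d'\le\infty$, provided that $np\to\infty$ and $d\gg(np+\log n)\log^2n$. For fixed $p$ it holds as soon as $d\gg n$. In particular, it gives the exact shape of the transition at which geometry is lost, for every diverging average degree. The proof bounds the effect of moving one latent point by a recursion of reflections. It then recovers the sharp constant by applying this bound to a larger graph.

## 1 Introduction

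A network built from latent positions carries a trace of their geometry, and the trace fades as the dimension grows. In the standard model $G(n,p,d)$, the points $X_1,\dots,X_n$ are independent and uniform on $\mathbb S^{d-1}$. Vertices $i$ and $j$ are adjacent when $\langle X_i,X_j\rangle\ge t_{p,d}$, where $t_{p,d}$ gives this event probability $p$. For fixed $n$ and $p$, the model converges to $G(n,p)$ as $d\to\infty$ [7], so we put $G(n,p,\infty)=G(n,p)$.

Bubeck, Ding, Eldan and Rácz [4] asked when $G(n,p,d)$ can be told apart from $G(n,p)$. With $A$ the adjacency matrix, they introduced the signed triangle count
$$\tau=\sum_{i<j<l}(A_{ij}-p)(A_{il}-p)(A_{jl}-p).$$
Their main theorem locates the transition at $d\asymp n^3$ for fixed $p$. For $p=c/n$ it gives detection when $d\ll\log^3n$, which they conjectured to be optimal.

We consider the more general problem
$$H_0:\ G\sim G(n,p,d'),\qquad H_1:\ G\sim G(n,p,d),\qquad d<d'\le\infty,$$
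and determine the performance of the best test. For finite $d'$, both graphs may be very far from $G(n,p)$, so there is no product measure around which to expand.

### 1.1 Related work

For $d'=\infty$ and $p\le 1/2$, the predicted threshold is $d\asymp(np\log(1/p))^3$. After the work of Brennan, Bresler and Nagaraj [3], indistinguishability at $p=c/n$ was proved for $d\gg\log^{36}n$ by Liu, Mohanty, Schramm and Yang [14]. Hunter, Milojević and Sudakov [12] established the predicted threshold for $n^{-1/5}\operatorname{polylog}n\le p\le1/3$. Du, Mao, Sun, Wu and Xu established it for $p\gtrsim n^{-2/3}/\log n$ [8], and then for $n^{-1+\delta}\le p=o(1)$ [9].

The limiting total variation distance inside the window was found for Wishart matrices by Rácz and Richey [18], and for graphs with fixed $p$ by Mao and Wee [15]. The latter is the closest result to ours. It is the case of Theorem 1 in which $p$ is fixed, $d\asymp n^3$ and $d'=\infty$.

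For two finite dimensions and $p=1/2$, consecutive dimensions are distinguishable when $d\ll n$ [4] and indistinguishable when $d\gg n$ [10]. The estimation of a fixed dimension is studied in [2].

### 1.2 Contributions and content of the paper

Let $\varphi$ and $\Phi$ be the standard normal density and distribution function. Put
$$q=\min(p,1-p),\qquad L=\log\frac1q,\qquad z_p=\Phi^{-1}(1-p),\qquad\beta=\frac{\varphi(z_p)}{\sqrt{p(1-p)}},$$
so that $\beta^2\asymp qL$. Define
$$\sigma(d,d')=\binom n3^{1/2}\beta^3\Big(\frac1{\sqrt d}-\frac1{\sqrt{d'}}\Big),\qquad\sigma_d=\sigma(d,d+1).$$

**Theorem 1.** *Let $n\to\infty$, and let $p$ and $d<d'\le\infty$ depend on $n$. Assume that either*

*(a) $nq\to\infty$ and $d\gg(nq+\log n)\log^2n$, or*

*(b) $p\in(0,1)$ is fixed and $d\gg n$.*

*Then*
$$\mathrm{TV}\big(G(n,p,d),G(n,p,d')\big)=(1+o(1))\Big(2\Phi\big(\tfrac12\sigma(d,d')\big)-1\Big),$$
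*and a test that thresholds $\tau$ attains this value up to a factor $1+o(1)$.*

The window $d\asymp(nqL)^3$ satisfies (a) whenever $nq\to\infty$. Since the error is relative, the theorem also gives the exact rate of convergence to $G(n,p)$ above the window.

When $d\lesssim nqL$ we already have $\sigma_d\gtrsim1$, and longer cycles should contribute. When $d\lesssim L^3$ the variance of $\tau$ changes. This suggests the following full range.

**Conjecture 1.** *The conclusion of Theorem 1 holds whenever $nq\to\infty$ and $d\gg nqL+L^3$.*

Theorem 1 proves this for fixed $p$ and for $nq=O(\log n)$. In between we fall short: condition (a) can be stronger by a factor $\log^2n$, or $\log n$ when $q$ is polynomially small.

The proof has two steps. Write $P_d$ and $\mathbb E_d$ for the law of $G(n,p,d)$ and its expectation, and let $H^2(P,P')=\sum(\sqrt P-\sqrt{P'})^2$. The first step is a bound of the right order.

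**Theorem 2.** *There is a universal constant $C$ such that, if $C(nq+\log\frac nq)\log^2\frac nq\le d<d'\le\infty$, then $H(P_d,P_{d'})\le C\sigma(d,d')$.*

Since $\mathrm{TV}\le H$, the case $p=c/n$, $d'=\infty$ gives the conjecture of [4].

The second step shows that a bounded statistic responds to the dimension only through its correlation with $\tau$. Let $\tau_3=\tau/\sqrt{\operatorname{Var}_\infty\tau}$.

**Theorem 3.** *Under the assumptions of Theorem 1,*
$$\sup_{|F|\le1}\big|\mathbb E_dF-\mathbb E_{d+1}F-\sigma_d\operatorname{Cov}_d(F,\tau_3)\big|=o(\sigma_d).$$

Section 2 analyzes signed triangles. Sections 3, 4 and 5 prove Theorems 2, 3 and 1. The appendix proves case (b) of Theorem 3.

The importance of what the graph reveals about a few latent points is emphasized in [8, 9]. Our recursion is in the spirit of information percolation [1, 17], and its averaging over random vertex sets resembles the pinning lemma [16]. The appendix uses log-concavity of the Gram matrix, as does [8], and a cubic expansion as in [15, 18].

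## 2 Estimates for signed triangles in a geometric graph

Throughout, $\lesssim$ and $\asymp$ hide universal constants. Let $f_m(x)=c_m(1-x^2/m)^{(m-3)/2}$, with $c_m\asymp1$, be the density of $\sqrt m$ times a coordinate of a uniform point of $\mathbb S^{m-1}$. Put $s_m=\sqrt m\,t_{p,m}$.

We have $|(\log f_m)'(x)|\gtrsim|x|$, with a matching upper bound for $|x|\le\sqrt m/2$. For $m\ge CL$ it follows that $q\asymp f_m(s_m)/(1+|s_m|)$. Hence
$$1+|s_m|\asymp\sqrt L,\qquad f_m(x)\asymp q\sqrt L\quad\text{whenever }|x-s_m|\lesssim L^{-1/2}.\tag{1}$$

Assume now that $d\ge CL^3$, and let $W_{ij}=\sqrt d\langle X_i,X_j\rangle$ for $i\ne j$, with $W_{ii}=0$. Choose $B\asymp\sqrt{\log(d/q)}$ so that $\mathbb P(|W_{12}|>B)\le(q/d)^{20}$. Then $B^3\lesssim\sqrt d$. In this section, contributions from outside the box $\{|W_{ij}|\le B\}$ are absorbed in the error terms.

For $r\le6$ points, the density of $(W_{ij})_{i<j}$ is
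$$f_d^{(r)}(w)=d^{-r(r-1)/4}\prod_{i=1}^{r-1}\frac{\Gamma(d/2)}{\pi^{i/2}\,\Gamma((d-i)/2)}\cdot\det\big(I+w/\sqrt d\big)^{(d-r-1)/2}.$$
Stirling's series and the series for $\log\det$ give, on the box,
$$f_d^{(r)}(w)=\prod_{i<j}\varphi(w_{ij})\cdot\exp\Big(\frac1{\sqrt d}\sum_{i<j<l}w_{ij}w_{il}w_{jl}+\varrho_d(w)\Big),\tag{2}$$
where $\varrho_d=O(B^4/d)$ and $\varrho_{d+1}-\varrho_d=O(B^4/d^2)$.

The case $r=2$ shows that the interval between $s_d$ and $s_{d+1}$ has probability $O(qB^4/d^2)$. Together with (1), it gives
$$|s_d-s_{d+1}|\lesssim\frac{B^4}{d^2},\qquad|t_{p,d}-t_{p,d+1}|\lesssim\frac1d,\qquad\varphi(s_d)=\varphi(z_p)\big(1+O(B^4/d)\big).\tag{3}$$

Write $h_{ij}=A_{ij}-p$ and $\chi=h_{12}h_{13}h_{23}$. Let $\tau_1$ and $\tau_2$ be the sums of $h_{ij}$ over pairs and of $h_{ij}h_{il}$ over wedges, each divided by its standard deviation under $P_\infty$.

A function of several of the $X_i$ is *degenerate* if integrating out any one of its variables gives zero. We use the Hoeffding decomposition into degenerate components, and write $k^\circ$ for the top component of $k$. By rotational invariance, a function of the graph has no component of order one.

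**Lemma 1.** *Suppose that $nq\to\infty$ and $d\gg nqL+L^3$. Then:*

*(i) $\mathbb E_d\tau_1=\mathbb E_d\tau_2=0$ and $\mathbb E_d\tau_3-\mathbb E_{d+1}\tau_3=(1+o(1))\sigma_d$.*

*(ii) Under $P_d$, the covariance matrix of $(\tau_1,\tau_2,\tau_3)$ tends to the identity. The order-two components of $\tau_2$ and $\tau_3$ tend to zero in $L^2$.*

*(iii) Under $P_d$, $\tau_3-\mathbb E_d\tau_3$ converges in law to $N(0,1)$.*

**Proof.** Here $B^3=o(\sqrt d)$. Consider a product $\Gamma$ of factors $h_{ij}$ on at most six vertices, involving $e$ distinct pairs. By (2),
$$\mathbb E_d\Gamma=\mathbb E_\infty\Gamma+o(q^e),\qquad\mathbb E_d|\Gamma|\lesssim q^e.\tag{4}$$

(i) The edges of a forest are independent, which gives the first claim. Put $\iota=d^{-1/2}-(d+1)^{-1/2}$ and $h(x)=\mathbf 1\{x\ge s_d\}-p$. Replacing $s_{d+1}$ by $s_d$ changes $\mathbb E_{d+1}\chi$ by $O(q^3B^4/d^2)$. On the box,
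$$f_d^{(3)}-f_{d+1}^{(3)}=f_d^{(3)}\big(\iota\,w_{12}w_{13}w_{23}+O(B^4/d^2)\big),\qquad f_d^{(3)}=(1+o(1))\varphi^{\otimes3}.$$
Also $\int xh\varphi=\varphi(s_d)\asymp q\sqrt L$ and $\int|xh|\varphi\lesssim q\sqrt L$. Therefore
$$\mathbb E_d\chi-\mathbb E_{d+1}\chi=(1+o(1))\,\iota\,\varphi(z_p)^3+O(q^3B^4/d^2).$$
The last term is of smaller order than the first, and (i) follows.

(ii) Let $\psi(x)=\mathbb E[h_{13}h_{23}\mid W_{12}=x]$. Comparing $f_d^{(3)}$ with $f_d^{\otimes3}$ gives
$$|\psi(x)|\lesssim q^2\big(L|x|/\sqrt d+B^4/d\big)=o(q^2)\qquad(|x|\le B).$$
Consequently
$$\mathbb E\,\psi(W_{12})^2\lesssim q^4L^3/d,\qquad\mathbb E\,h_{12}^2\psi(W_{12})^2\lesssim q^5L^3/d.\tag{5}$$
The conditional mean of a wedge given two of its points is $0$ or $\psi$. That of $\chi$ given $X_1,X_2$ is $h_{12}\psi(W_{12})$. So the order-two components of $\tau_2$ and $\tau_3$ have variance $O(nq^2L^3/d)=O(nqL/d)=o(1)$. Moreover,
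$$\|h_{12}h_{13}-(h_{12}h_{13})^\circ\|_2=o(q),\qquad\|\chi-\chi^\circ\|_2=o(q^{3/2}).\tag{6}$$
By (4) and (6), the order-three components of $\tau_2$ and $\tau_3$ are asymptotically orthonormal. Finally, $\tau_1$ is purely of order two and has variance one.

(iii) We use de Jong's theorem [6]. It states that a sum of degenerate terms of a fixed order, with variance one, is asymptotically standard normal under two conditions. Its fourth moment must tend to $3$, and the largest share of the variance involving a single index must tend to $0$. For the order-three component of $\tau$, this share is $3/n$.

Since $|h_{ij}|\ge q$, we have $\chi^\circ=(1+o(1))\chi$ uniformly on the box. In the fourth moment, only quadruples of triples that cover each of their vertices at least twice contribute. Such a quadruple has $v\le6$ vertices and covers $e\ge v$ pairs. By (4), the fourth moment is $\mathbb E_\infty\tau^4+o((nq)^6)$.

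In $\mathbb E_\infty\tau^4$, the terms with $v\le5$ sum to $O((nq)^5)$. The nonzero terms with $v=6$ consist of two disjoint triples, each taken twice. They contribute $(3+o(1))(\operatorname{Var}_\infty\tau)^2$. ∎

## 3 Proof of Theorem 2

We pass from dimension $d$ to $d+1$ by changing the rule for one edge at a time. Changing one rule amounts to moving one latent point slightly. Moving a point in turn changes the rule for each edge at that point. We show that this recursion contracts.

In this section $N$ is an upper bound on the number of vertices, and
$$\Lambda=\log\frac{Nd}q,\quad\gamma=\sqrt{\frac Ld},\quad\lambda=q\gamma^2,\quad\delta=e^{-10\Lambda},\quad b=C_1\sqrt{\frac\Lambda d},\quad K=\lceil4\Lambda\rceil.$$
We assume
$$d\ge C_0(Nq+\Lambda)\Lambda^2.\tag{7}$$
Here $C_1$ is a large universal constant. Implied constants may depend on $C_1$ but not on $C_0$, which is chosen last. For $N=2n$, the hypothesis of Theorem 2 implies (7). Indeed, if $d\le(n/q)^{10}$ then $\Lambda\lesssim\log(n/q)$. Otherwise $n\le d^{1/10}$ and $\Lambda\lesssim\log d$.

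We write $x_E$ for the orthogonal projection of $x$ onto a subspace $E$. If $X$ is uniform on $\mathbb S^{m-1}$, then concentration of measure [13] gives
$$|X_E|=\sqrt{\dim E/m}+O\big(\sqrt{\Lambda/m}\big)\quad\text{outside an event of probability }e^{-11\Lambda}.\tag{8}$$

### 3.1 A decoupling inequality

For a finite set $V$, let $R_\rho$ contain each element independently with probability $\rho$.

**Lemma 2.** *Let $(\mathcal F_R)_{R\subset V}$ be an increasing family of $\sigma$-fields, and put $\|Z\|_R=\|\mathbb E[Z\mid\mathcal F_R]\|_2$. Suppose that $Z_T\in L^2$, indexed by the $j$-subsets of $V$, satisfy $\mathbb E[Z_T\mid\mathcal F_{V\setminus v}]=0$ for all $v\in T$. Then for $0\le\rho<\rho'\le1$,*
$$\mathbb E\Big\|\sum_TZ_T\Big\|_{R_\rho}^2\le\Big(\frac j{\rho'-\rho}\Big)^j\sum_T\mathbb E\|Z_T\|^2_{R_{\rho'}\cup T}.$$

**Proof.** Let $j=1$. Put $S_R=\mathbb E[\sum_vZ_v\mid\mathcal F_R]$ and $I(R)=\mathbb ES_R^2$. Then
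$$I(R)=\sum_{v\in R}\mathbb E\big[Z_v(S_R-S_{R\setminus v})\big]\le\sum_{v\in V}\|Z_v\|_{R\cup v}\big(I(R\cup v)-I(R\setminus v)\big)^{1/2}.$$
Let $g(s)=\mathbb EI(R_s)$ and $a=\sum_v\mathbb E\|Z_v\|^2_{R_{\rho'}\cup v}$. The Margulis–Russo formula gives $g'(s)=\sum_v\mathbb E[I(R_s\cup v)-I(R_s\setminus v)]$. By Cauchy–Schwarz and the monotonicity of $\|\cdot\|_R$, we get $g^2\le ag'$ on $[\rho,\rho']$. If $g(\rho)>0$, integrating $(-1/g)'\ge1/a$ yields $g(\rho)\le a/(\rho'-\rho)$.

For general $j$, write $\sum_TZ_T=\frac1j\sum_v\sum_{T\ni v}Z_T$. Apply the case $j=1$ with increment $(\rho'-\rho)/j$. Then apply the induction hypothesis to each family $(\mathcal F_{R\cup v})_{R\subset V\setminus v}$. ∎

**Lemma 3.** *Let $(O_R)_{R\subset V}$ be finite-valued observations, generated from switches $\xi\in\{0,1\}^V$ and independent randomness. Suppose that $O_R$ involves only the switches in $R$, and is a function of $O_{R'}$ when $R\subset R'$. Then*
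$$\mathbb E\,H^2\big(O_{R_\rho}|_{\xi\equiv0},\,O_{R_\rho}|_{\xi\equiv1}\big)\lesssim\frac1{\rho'-\rho}\sum_v\max_{\xi_{V\setminus v}}\mathbb E\,H^2\big(O_{R_{\rho'}\cup v}|_{\xi_v=0},\,O_{R_{\rho'}\cup v}|_{\xi_v=1}\big),$$
*where the expectations are over the random sets.*

**Proof.** Let the switches be independent Bernoulli$(\theta)$, and put $Z_v=(\xi_v-\theta)/(\theta(1-\theta))$. The Fisher information of $(R_\rho,O_{R_\rho})$ about $\theta$ is $\mathcal I(\theta)=\mathbb E\|\sum_vZ_v\|^2_{R_\rho}$. The left side is at most $\big(\frac12\int_0^1\sqrt{\mathcal I}\big)^2$.

If $P^a$ is the law of $O_R$ given $\xi_v=a$, then
$$\|Z_v\|_R^2=\sum\frac{(P^1-P^0)^2}{\theta P^1+(1-\theta)P^0}\le\frac{2H^2(P^0,P^1)}{\min(\theta,1-\theta)}.$$
Now use Lemma 2, the convexity of $H^2$, and the integrability of $\min(\theta,1-\theta)^{-1/2}$. ∎

### 3.2 Pins and moves

We realize both dimensions on $\mathbb S^d\subset\mathbb R^{d+1}$. Let $e_*$ be the last basis vector. We call $\langle x,e_*\rangle$ the *height* of $x$, and call vectors of $\mathbb R^d=e_*^\perp$ *horizontal*. Put $\pi_1x=x$ and $\pi_0x=x_{\mathbb R^d}/|x_{\mathbb R^d}|$.

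A pair of *type* $\varepsilon\in\{0,1\}$ with positions $x,y$ is an edge when $\langle\pi_\varepsilon x,\pi_\varepsilon y\rangle\ge t_{p,d+\varepsilon}$. Equivalently, $x$ lies in the *cap* $\mathcal C_\varepsilon(y)=\{D\ge0\}$, where
$$D(x)=d\big(\langle x,\pi_\varepsilon y\rangle-t_\varepsilon(x)\big),\qquad t_1(x)=t_{p,d+1},\qquad t_0(x)=t_{p,d}\sqrt{1-\langle x,e_*\rangle^2}.$$
We call $\pi_\varepsilon y$ the *center* and $D$ the *margin* of the cap. Every cap has measure $p$. If all positions are independent and uniform and all pairs have type $\varepsilon$, the graph has law $P_{d+\varepsilon}$.

A *system* consists of the following.

- A set $V$ of at most $N$ free vertices, with independent uniform positions and a fixed type for each pair.
- Pins $1,\dots,k$. Pin $i$ has two fixed positions $Y_i,Y_i'$, which may coincide. Positions of different pins have inner product at most $b$ in absolute value.
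- For each pin and each free vertex, a type and a choice of one of the pin's two positions. These determine the edge between them.

For $R\subset V$, the observation $O_R$ lists the edges inside $R$ and the edges between $R$ and the pins. Pairs of pins are not observed.

A *plane* will always mean $\Pi=\operatorname{span}(u,e_*)$, with $u$ a horizontal unit vector. Given a plane, put $w(x)=1+d|x_\Pi|^2$ and $w_i=\max(w(Y_i),w(Y_i'))$. For uniform $X$, each moment of $w(X)$ is bounded.

A *move* is a system together with a plane containing $Y_k-Y_k'$, such that one of the following holds:

1. $|y_\Pi|\le b$ for all pin positions $y$;
2. $Y_k-Y_k'$ is parallel to $u$, and $|y_\Pi|\le3b$ for all pin positions $y$.

Compare the law of $O_R$ when all edges at pin $k$ use $Y_k$ with its law when they all use $Y_k'$. The *cost* of the move at density $\rho$ is $H^2$ between these laws, averaged over $R=R_\rho$. Let $M_k(\rho)$ be the supremum of $\mathrm{cost}/w_k$ over all moves with $k$ pins.

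**Lemma 4.** *Given a move and a type $\varepsilon$, there are a plane $\Pi'=\operatorname{span}(u',e_*)$ and a unit vector $e\in\Pi'$ with the following properties. Reflection in $e^\perp$ exchanges $\mathcal C_\varepsilon(Y_k)$ and $\mathcal C_\varepsilon(Y_k')$, together with their centers. The weights defined by $\Pi'$ are $O(w_i)$. Either all pin positions satisfy $|y_{\Pi'}|\le b$, or $e=u'$ and they all satisfy $|y_{\Pi'}|\le3b$.*

**Proof.** In case 2, take $\Pi'=\Pi$ and $e=u$. This reflection preserves heights and commutes with $\pi_0$. In case 1 with $\varepsilon=1$, take $\Pi'=\Pi$ and $e$ parallel to $Y_k-Y_k'$.

In case 1 with $\varepsilon=0$, let $ax$ be the common projection of $Y_k$ and $Y_k'$ onto $\Pi^\perp$, where $|x|=1$ and $a\ge\sqrt{1-b^2}$. The two centers are $x\cos\theta+u\sin\theta$ and $x\cos\theta'+u\sin\theta'$, with $|\theta|,|\theta'|\le|(Y_k)_\Pi|/a$. Take
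$$e=u'=u\cos\tfrac{\theta+\theta'}2-x\sin\tfrac{\theta+\theta'}2.$$
A position $y$ of pin $k$ has $|\langle y,u'\rangle|\le2|y_\Pi|$, so $|y_{\Pi'}|\le3|y_\Pi|$. Any other pin position has $|\langle y,x\rangle|\le2b$, so $|y_{\Pi'}|\le|y_\Pi|+3b^2$. Since $db^4\le1$, the claims follow. ∎

### 3.3 The margin of an edge given the rest of the graph

Fix a system with $k\le K$ pins and a plane with $|y_\Pi|\le3b$ for all pin positions. Fix a set $R$ and a vertex $v\in R$, with position $X$. Let $y_i$ and $D_i$ be the center and margin of the cap that joins $v$ to pin $i$, and put $A_i=\mathbf 1\{D_i(X)\ge0\}$. Let $O^-$ be $O_R$ without $A_1,\dots,A_k$. The centers satisfy $|\langle y_i,y_j\rangle|\le2b$ for $i\ne j$, and $|(y_i)_\Pi|\le4b$.

**Lemma 5.** *Let $j\le k$, and let $\omega\ge1$ be a function of $X_\Pi$ with $\omega\lesssim\Lambda$ when $|X_\Pi|\le b$.*

*(a) Let $E=\Pi$, or $E=\operatorname{span}(\Pi,y_i)$ with $i\ne j$. If $|X_\Pi|\le b$ and $|X_E|\lesssim b$, then $\mathbb P(|D_j|\le\omega\mid X_E)\lesssim q\gamma\omega$.*

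*(b) If $F\in[0,1]$ is a function of $O^-$, $X_\Pi$ and $(D_i)_{i\ne j}$, then for $a\in\{0,1\}$,*
$$\mathbb E\big[F\,\omega^{-1}\mathbf 1\{|D_j|\le\omega\}\big]\lesssim\gamma\,\mathbb E\big[F\,\mathbf 1\{A_j=a\}\big]+\delta.$$

**Proof.** Write $y=y_j$. When $|X_\Pi|\le b$, the event $|D_j|\le\omega$ confines $\sqrt d\langle X,y\rangle$ to within $\omega/\sqrt d\le L^{-1/2}$ of its threshold.

(a) Given $X_E$, we have $\sqrt d\langle X,y\rangle=\mu+\nu\zeta$, where $\zeta$ has density $f_{d-1}$ or $f_{d-2}$. Here $|\mu|\lesssim\sqrt d\,b^2\lesssim L^{-1/2}$ and $|\nu-1|\lesssim b^2\lesssim1/L$. The threshold is $s_{d+\varepsilon}+O(L^{-1/2})$, where $\varepsilon$ is the type. Near it, both densities are $O(f_{d+\varepsilon})$. Now apply (1).

(b) We construct a $\sigma$-field that essentially determines $F$ but leaves $\langle X,y\rangle$ spread out.

Let $E_0=\operatorname{span}(\Pi,y_i:i\ne j)$. Since $Kb$ is small, the Gram matrix of these spanning vectors is at least $I/2$. Hence $|y_{E_0}|^2\lesssim Kb^2$, and $|y_{E_0}|^2\le1/\Lambda$ by (7). Choose a subspace $E\subset E_0^\perp$ that contains $y-y_{E_0}$ and has dimension
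$$m=\Big\lfloor\frac d{L\Lambda}\Big\rfloor\ge\frac{C_0}2(Nq+\Lambda)\frac\Lambda L.$$

For a free vertex $l\ne v$, let $\varepsilon_l$ be the type of $vl$ and put $x_l=\pi_{\varepsilon_l}X_l$. The estimates that follow hold outside an event of probability $O(\delta)$. By (8), we have $|X_\Pi|\le b$ and $d|X_E|^2/m\in[0.9,1.1]$. Also $|\langle X_E,x_l\rangle|\le\eta$ for all $l$, where $\eta\asymp(Ld)^{-1/2}$.

Call $l$ *active* if $|\langle X_{E^\perp},x_l\rangle-t_{\varepsilon_l}(X)|\le\eta$. For inactive $l$, the edge $vl$ is then determined by the sign of this difference. An active $l$ satisfies $|\langle X,x_l\rangle-t_{\varepsilon_l}(X)|\le2\eta$. Given $X$, these last events are independent, and each has probability $O(q)$ by (1). By Chernoff's bound, there are $O(Nq+\Lambda)$ active vertices.

Let $U$ be the span of the vectors $(x_l)_E$ over active $l$. Activity depends only on components in $E^\perp$, and $E$ is horizontal. So, given its dimension, $U$ is a uniformly random subspace of $E$. The direction of $X_E$ is uniform and independent of $U$. By (8),
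$$|y_U|^2\lesssim\frac{Nq+\Lambda}m,\qquad|X_U|^2\lesssim\frac{Nq+\Lambda}d,\qquad\sqrt d\,|\langle X,y_U\rangle|\lesssim\sqrt\Lambda\,|y_U|\lesssim\sqrt L,$$
and $\sqrt d\,|\langle X,y_{E_0}\rangle|\lesssim1$.

Let $\mathcal G$ be generated by $(X_l)_{l\ne v}$, $X_{E^\perp}$ and $X_U$. The edges from $v$ to active vertices are $\mathcal G$-measurable, and so are $X_\Pi$ and $(D_i)_{i\ne j}$. Thus $F$ agrees with a $\mathcal G$-measurable variable in $[0,1]$ outside an event of probability $O(\delta)$.

Given $\mathcal G$, the component of $X$ in $E\cap U^\perp$ is uniform on a sphere. Hence $\sqrt d\langle X,y\rangle=\mu+\nu\zeta$, where $\mu,\nu$ are $\mathcal G$-measurable and $\zeta$ has density $f_{m'}$. By the estimates above, $m'\ge m/2$, $|\mu|\lesssim\sqrt L$ and $\nu\in[1/2,2]$. The density of such a variable varies by a bounded factor within $L^{-1/2}$ of the threshold. Therefore
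$$\mathbb P(|D_j|\le\omega\mid\mathcal G)\lesssim\omega\gamma\,\mathbb P(A_j=a\mid\mathcal G)$$
outside an event of probability $O(\delta)$, and (b) follows. ∎

We use (b) as follows. Let $P$ be the law of $O_R=(o,A_k)$, and let $P'$ be its law after the cap defining $A_k$ is replaced by another cap. Put $\Delta(o)=P(o,1)-P'(o,1)$. The law of $o$ does not change, so
$$H^2(P,P')\le Q(\Delta):=\sum_{o,a}\min\Big\{|\Delta(o)|,\frac{\Delta(o)^2}{P(o,a)}\Big\}.$$
The functional $Q$ is monotone in $|\Delta|$, and $Q(\Delta_1+\dots+\Delta_r)\le r^2\sum_iQ(\Delta_i)$.

**Lemma 6.** *Suppose that $\Delta^2\le\alpha\alpha'$, where $\alpha,\alpha'\ge0$ and $\sum_o\alpha\lesssim\Lambda^2$. Suppose also that $\sum_{o\in S}\alpha'\le cP(S,a)+O(\delta)$ for every set $S$ and both values of $a$. Then $Q(\Delta)\lesssim c\sum_o\alpha+\lambda^4$.*

**Proof.** Fix $a$ and let $S=\{o:\alpha'(o)>2cP(o,a)\}$. The hypothesis gives $\sum_S\alpha'\lesssim\delta$. Hence $\sum_S|\Delta|\lesssim\Lambda\sqrt\delta\lesssim\lambda^4$. Outside $S$, we have $\Delta^2/P(o,a)\le2c\alpha$. ∎

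### 3.4 The cost of a move

**Lemma 7.** *For $2\le k\le K$ and $\rho<\rho'\le1$, a move with $k$ pins has cost at density $\rho$ at most*
$$\frac{CN\lambda}{\rho'-\rho}\,w_k\Big(M_{k+1}(\rho')+k^2\lambda\sum_{i<k}w_i\Big).$$

**Proof.** Apply Lemma 3, where $\xi_v$ chooses which position of pin $k$ is used for its edge to $v$. It suffices to fix $v$ and all other switches, and to prove that
$$\mathbb E\,Q(\Delta)\lesssim\lambda w_kM_{k+1}(\rho')+k^2\lambda^2w_k\sum_{i<k}w_i.\tag{9}$$
Here $R=R_{\rho'}\cup v$, and $\Delta$ arises from replacing $\mathcal C=\mathcal C_\varepsilon(Y_k)$ by $\mathcal C'=\mathcal C_\varepsilon(Y_k')$.

Replace $\Pi$ by the plane of Lemma 4, and write $x\mapsto\bar x$ for the reflection. Note that $w(\bar x)=w(x)$. Call $x$ *good* if $|x_\Pi|\le b$ and $|\langle x,y\rangle|,|\langle\bar x,y\rangle|\le b$ for all pin positions $y$. The remaining points have measure $O(\delta)$.

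Let $r_x$ be the law of $O^-$ given $X=x$. For good $x$, turning $v$ into a new pin with positions $x,\bar x$ produces a move with $k+1$ pins. Thus, averaging over $R$,
$$\mathbb E\,H^2(r_x,r_{\bar x})\le M_{k+1}(\rho')\,w(x).\tag{10}$$

Write $o=(o^-,a_1,\dots,a_{k-1})$, and let $\mathbf 1_o(x)$ indicate that $A_i=a_i$ for all $i<k$ when $X=x$. The reflection maps $\mathcal C\setminus\mathcal C'$ onto $\mathcal C'\setminus\mathcal C$, so
$$\Delta(o)=\int_{\mathcal C\setminus\mathcal C'}\big(\mathbf 1_o(x)r_x(o^-)-\mathbf 1_o(\bar x)r_{\bar x}(o^-)\big)\,dx.$$

Let $\omega_i=C\sqrt{w_iw(x)}$ with $C$ large, and let $\mathcal L_i$ be the set of good $x$ with $|D_i(x)|\le\omega_i$. The margins of $\mathcal C$ and $\mathcal C'$ differ by at most $2d|x_\Pi||(y_k)_\Pi|\le\omega_k$. So the good points of $\mathcal C\triangle\mathcal C'$ lie in $\mathcal L_k$. For good $x$ and $i<k$,
$$|D_i(x)-D_i(\bar x)|\le2d|x_\Pi||(y_i)_\Pi|+d|t_{p,d}||x_\Pi|^2\le\omega_i.$$
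So if the reflection changes $A_i$, then both $x$ and $\bar x$ lie in $\mathcal L_i$.

Let $\mathcal E$ be the set of good points of $\mathcal C\setminus\mathcal C'$ at which the reflection changes none of $A_1,\dots,A_{k-1}$. Up to a term of total mass $O(\delta)$, we have $|\Delta|\le|\Delta_0|+\sum_{1\le i<k}\Delta_i$, where
$$\Delta_0=\int_{\mathcal E}\mathbf 1_o\,(r_x-r_{\bar x})\,dx,\qquad\Delta_i=\int_{\mathcal L_k\cap\mathcal L_i}\mathbf 1_o\,r_x\,dx.$$

By Cauchy–Schwarz,
$$\Delta_0^2\le\int_{\mathcal E}\omega_k\mathbf 1_o\big(\sqrt{r_x}-\sqrt{r_{\bar x}}\big)^2dx\cdot2\int_{\mathcal L_k}\omega_k^{-1}\mathbf 1_o\,r_x\,dx.$$
By Lemma 5(b), Lemma 6 applies with $c\asymp\gamma$. Using (10) and Lemma 5(a),
$$\mathbb E\,Q(\Delta_0)\lesssim\gamma M_{k+1}(\rho')\int_{\mathcal L_k}\omega_kw\,dx+\lambda^4\lesssim\lambda w_kM_{k+1}(\rho')+\lambda^4.$$

Similarly,
$$\Delta_i^2\le\int_{\mathcal L_k\cap\mathcal L_i}\omega_k\omega_i\mathbf 1_o\,r_x\,dx\cdot\int_{\mathcal L_k\cap\mathcal L_i}(\omega_k\omega_i)^{-1}\mathbf 1_o\,r_x\,dx.$$
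To sum the second factor over $o\in S$, first apply Lemma 5(b) at pin $i$, once for each value $a'$ of $A_i$. For $F$, take $\omega_k^{-1}\mathbf 1\{|D_k|\le\omega_k\}$ times the indicator that $o$, with $a_i$ set to $a'$, lies in $S$. The sum is then
$$O\Big(\gamma\,\mathbb E\big[\omega_k^{-1}\mathbf 1\{|D_k|\le\omega_k\}\mathbf 1\{o\in S\}\big]+\delta\Big).$$
A further application at pin $k$ shows that Lemma 6 holds with $c\asymp\gamma^2$. Using Lemma 5(a) twice,
$$Q(\Delta_i)\lesssim\gamma^2\int_{\mathcal L_k\cap\mathcal L_i}\omega_k\omega_i\,dx+\lambda^4\lesssim\gamma^2(q\gamma)^2w_kw_i=\lambda^2w_kw_i.$$
This proves (9). ∎

We now iterate. Every move has $w_i\lesssim\Lambda$, and (7) gives $N\lambda\Lambda\le1/C_0$. With increments $1/(8K)$, Lemma 7 yields
$$M_k(\rho)\le\tfrac12M_{k+1}\big(\rho+\tfrac1{8K}\big)+k^3\Lambda\lambda.$$
Since $M_{K+1}\le2$ and $2^{-K}\lesssim\lambda$, we get $M_k(7/8)\lesssim\Lambda\lambda$ for $k=4,5$.

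Two steps with increment $1/16$ remove the factor $\Lambda$. The first gives $M_k(13/16)\lesssim N\lambda\cdot\Lambda\lambda\lesssim\lambda$ for $k=3,4$. The second shows that, for $k=2,3$,
$$\text{every move has cost }O\Big(N\lambda^2w_k\sum_{i<k}w_i\Big)\text{ at density }3/4.\tag{11}$$

Suppose now that each pin has a single position $Y_i$, of height $z_i$. By invariance under the orthogonal group of $\mathbb R^d$, the law of $(R_{3/4},O_{R_{3/4}})$ depends on the positions only through their heights and inner products.

**Lemma 8.** *Let $k\in\{2,3\}$, and suppose that all heights and inner products involved are at most $b/2$ in absolute value. The following changes alter the law of $(R_{3/4},O_{R_{3/4}})$ by the stated amounts in $H^2$.*

*(a) If $z_k=0$, changing $\langle Y_k,\pi_0Y_1\rangle$ by $s$ and nothing else: $O\big(N\lambda^2(1+d|s|)^2\max_i(1+dz_i^2)\big)$.*

*(b) If $k=2$, setting $z_2$ to zero while keeping $\langle Y_2,\pi_0Y_1\rangle$: $O\big(N\lambda^2(1+dz_1^2)(1+dz_2^2)\big)$.*

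**Proof.** (a) By the triangle inequality for $H$, we may assume $|s|\le1/d$. Choose a horizontal unit vector $u$ with $\langle u,\pi_0Y_1\rangle=d^{-1/2}$, and with $u\perp Y_2$ if $k=3$. Realize the two configurations by placing pin $k$ at $x\pm\frac12s\sqrt d\,u$. Here $x\perp u$ is horizontal, has the midpoint inner products with the other pins, and has the norm that makes both positions unit vectors. This is a move with $w_k\le2$, and (11) applies.

(b) Choose a horizontal unit vector $u$ orthogonal to $Y_1$ and $Y_2$. Apply (11) with $Y_2'=Y_2-z_2e_*+z_2u$. ∎

### 3.5 Concluding the proof

Take $N=2n$ free vertices. Give each a switch, and give a pair type 1 exactly when both of its switches are on. Since $|R_{1/2}|\ge n$ with probability at least $1/2$, Lemma 3 with densities $1/2$ and $5/8$ reduces the problem to switching one vertex. That switch changes the types of pairs at this vertex. Apply Lemma 3 to these pairs, with densities $5/8$ and $3/4$. We obtain
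$$H^2(P_d,P_{d+1})\lesssim N^2\max\mathbb E\,H^2(P,P').\tag{12}$$
Here $P$ and $P'$ are the laws of the graph on $R_{3/4}\cup\{1,2\}$ when the pair $12$ has type 0 and type 1, respectively. The maximum is over the other types.

By convexity we may condition on $X_1=y$, so that vertex 1 becomes a pin. In this subsection write $w(x)=1+d\langle x,e_*\rangle^2$. At a total cost $O(\delta)$, assume that $|\langle y,e_*\rangle|\le b/4$, and discard the positions $x$ of vertex 2 for which $|\langle x,e_*\rangle|$ or $|\langle x,\pi_0y\rangle|$ exceeds $b/4$.

By (3) and $db^3\lesssim1$, the margins of $\mathcal C_0(y)$ and $\mathcal C_1(y)$ then differ by at most $\omega(x)=C\sqrt{w(y)w(x)}$. So the retained points of their symmetric difference lie in the set $\mathcal L$ of retained points with $|D|\le\omega$, where $D$ is the margin of $\mathcal C_0(y)$.

Let $r_x$ be the law of all edges other than $12$, given $X_2=x$. For $x,x'\in\mathcal L$ we have $d|\langle x-x',\pi_0y\rangle|\lesssim\omega(x)+\omega(x')$. Using Lemma 8(b) twice and Lemma 8(a) once,
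$$\mathbb E\,H^2(r_x,r_{x'})\lesssim N\lambda^2w(y)^2\big(w(x)+w(x')\big).$$

The sets $\mathcal C_0(y)\setminus\mathcal C_1(y)$ and $\mathcal C_1(y)\setminus\mathcal C_0(y)$ have equal measure. Let $\varpi$ be any coupling of the uniform measure restricted to each of them, so that $\Delta=\int(r_x-r_{x'})\,d\varpi$. After removing the pairs that contain a discarded point,
$$\Delta^2\le\int\big(\omega(x)+\omega(x')\big)\big(\sqrt{r_x}-\sqrt{r_{x'}}\big)^2d\varpi\cdot2\int_{\mathcal L}\omega^{-1}r_x\,dx.$$
Since $\omega$ increases with $w$, we have $(\omega(x)+\omega(x'))(w(x)+w(x'))\le2\omega(x)w(x)+2\omega(x')w(x')$. Apply Lemmas 5 and 6, with any plane for which $u\perp y$. They give
$$\mathbb E\,Q(\Delta)\lesssim\gamma N\lambda^2w(y)^2\int_{\mathcal L}\omega w\,dx+\lambda^4\lesssim N\lambda^3w(y)^3.$$

Averaging over $y$ and using (12), we find $H(P_d,P_{d+1})\lesssim(N\lambda)^{3/2}\asymp\sigma_d$ for $n\ge3$. For $n\le2$ the laws coincide. Summing over dimensions proves Theorem 2 for finite $d'$. Letting $d'\to\infty$ gives the remaining case. ∎

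## 4 Proof of Theorem 3

This section treats case (a), in which Lemma 1 applies and $\sigma_d\to0$. On $Mn$ vertices, the bound of Theorem 2 grows by a factor $M^{3/2}$. If a statistic has no Hoeffding components of orders one to three, averaging it over $n$-subsets shrinks its fluctuations by the larger factor $M^2$. Such a statistic therefore cannot respond to the dimension at leading order.

### 4.1 The components of order two and three

**Lemma 9.** *Let $g$ be a function of $G(n,p,d)$ that is invariant under relabeling. Suppose that $\operatorname{Var}g=O(1)$, $\|g\|_\infty\lesssim(n/q)^{3/2}$, and $\operatorname{Cov}(g,\tau_i)=o(1)$ for $i=1,2,3$. Then its Hoeffding components of orders two and three tend to zero in $L^2$.*

**Proof.** Fix $j\in\{2,3\}$. For a symmetric function $k$ of $j$ points, put
$$S(k)=\binom nj^{-1/2}\sum_{T\subset[n],\,|T|=j}k(X_T),\qquad\hat k=\mathbb E[k(X_T)\mid G_T],$$
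where $G_T$ is the graph induced on $T$. The order-$j$ component of $g$ is $S(k)$ for a degenerate $k$ with $\|k\|_2=O(1)$ and $\|k\|_\infty\lesssim n^3q^{-3/2}$. Its squared norm is $\operatorname{Cov}(g,S(k))$. We split $k$ as $\hat k^\circ+(k-\hat k^\circ)$.

*The part visible in $G_T$.* If $j=2$, then $\hat k=\hat k^\circ$ is a multiple of $h_{12}$, and $S(\hat k)$ is a bounded multiple of $\tau_1$.

If $j=3$, write $\hat k=k_0+k_1$. Here $k_0$ is a combination of $1$ and the $h_{il}$, and $k_1$ is a combination of $q^{-1}\sum\text{wedges}$ and $q^{-3/2}\chi$. We have $\hat k^\circ=k_1^\circ$, and its norm is $O(1)$. By Lemma 1(ii), the two coefficients of $k_1$ are bounded. By (6), $\hat k-\hat k^\circ=k_0+o(1)$ in $L^2$. The degeneracy of $k$ makes $\hat k$ orthogonal to $k_0$. Hence
$$\|\hat k-\hat k^\circ\|_2^2=\mathbb E\big[\hat k(\hat k-\hat k^\circ)\big]=o(1).$$

In both cases, $S(\hat k^\circ)$ is a bounded combination of the centered $\tau_i$, up to $o(1)$ in $L^2$. So $\operatorname{Cov}(g,S(\hat k^\circ))=o(1)$.

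*The remainder.* Apply Lemma 2 on $N=2n$ vertices, with $\mathcal F_R$ generated by $G_R$ and densities $1/2$ and $3/4$. For any symmetric degenerate $Z$, it gives
$$\big\|\mathbb E[S(Z)\mid G]\big\|_2^2\lesssim\mathbb E\|Z(X_T)\|^2_{R_{3/4}\cup T}.\tag{13}$$
We take $Z=k-\hat k^\circ$. On the right side we may replace $Z$ by $k-\hat k$, at a cost $o(1)$.

Let $r_x$ be the law, given $X_T=x$, of $R_{3/4}$ together with the observed edges not inside $T$. Let $r^a$ be the average of $r_x$ over the cell $\{G_T=a\}$. Since $k-\hat k$ has mean zero on each cell,
$$\Big(\int_a(k-\hat k)\,r_x\Big)^2=\Big(\int_a(k-\hat k)(r_x-r^a)\Big)^2\le\int_a(k-\hat k)^2|r_x-r^a|\cdot2\int_ar_x.$$
Dividing by $\int_ar_x$ and summing over all observations gives
$$\mathbb E\|k-\hat k\|^2_{R_{3/4}\cup T}\le4\,\mathbb E\big[(k-\hat k)^2\,\mathrm{TV}(r_{X_T},r^{G_T})\big].\tag{14}$$
This is a form of the classical bound on maximal correlation by Dobrushin's coefficient [5].

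Call $x$ *typical* if its inner products are at most $b/2$ in absolute value. This fails with probability $O(\delta)$. Apply Lemma 8(a), with all types and heights zero, to one inner product at a time. For typical $x,x'$, we get
$$H^2(r_x,r_{x'})\lesssim N\lambda^2d\Lambda\lesssim N\lambda\Lambda=o(1).$$
By (2), each cell has probability $\gtrsim q^3$. So $\mathrm{TV}(r_x,r^a)=o(1)$ uniformly over typical $x$. The other $x$ contribute $O(\|k\|_\infty^2\delta)=o(1)$ to (14). By (13), $\operatorname{Cov}(g,S(k-\hat k^\circ))=o(1)$. ∎

### 4.2 Concluding the proof

Let $|F|\le1$. After averaging over relabelings, we may assume that $F$ is invariant. Put
$$g=F-\sum_{i=1}^3\operatorname{Cov}_d(F,\tau_i)\,\tau_i.$$
By Lemma 1(i), it suffices to show that $\mathbb E_dg-\mathbb E_{d+1}g=o(\sigma_d)$.

For any laws $P,P'$, statistic $Y$ and constant $c$, Cauchy–Schwarz gives
$$(\mathbb EY-\mathbb E'Y)^2\le2H^2(P,P')\big(\mathbb E(Y-c)^2+\mathbb E'(Y-c)^2\big).\tag{15}$$
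Apply this to $Y=F\cdot(\tau_i-\mathbb E_d\tau_i)$. With Theorem 2 and Lemma 1, it shows that $\operatorname{Cov}_{d+1}(F,\tau_i)=\operatorname{Cov}_d(F,\tau_i)+o(1)$. Therefore $g$ satisfies the hypotheses of Lemma 9 in both dimensions.

Fix an integer $M$. In a graph on $Mn$ vertices, let $Y$ be the average of $g$ over all induced subgraphs on $n$ vertices. Then $Y$ has the same mean as $g$. Let $g^{(j)}$ be the order-$j$ component of $g$. In either dimension, Hoeffding's variance formula [11] gives
$$\operatorname{Var}Y=\sum_{j\ge1}\frac{\binom nj}{\binom{Mn}j}\|g^{(j)}\|_2^2\le\sum_{j\ge1}M^{-j}\|g^{(j)}\|_2^2\lesssim M^{-4}+o(1).$$
By Theorem 2, the two graphs on $Mn$ vertices are at Hellinger distance $O(M^{3/2}\sigma_d)$, which tends to zero. Apply (15) with $c$ the midpoint of the two means, and rearrange:
$$|\mathbb E_dg-\mathbb E_{d+1}g|\lesssim M^{3/2}\sigma_d\big(M^{-2}+o(1)\big).$$
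Let $n\to\infty$ and then $M\to\infty$. ∎

## 5 Proof of Theorem 1

Lemma 1 and Theorem 3 hold along every admissible sequence of dimensions. Their errors are therefore uniform over all dimensions $m\ge d$. The case $d'=\infty$ is obtained below by letting $m\to\infty$. Passing to a subsequence, assume that $\sigma=\sigma(d,d')=\sum_{d\le m<d'}\sigma_m$ converges in $[0,\infty]$.

*Lower bound.* By Lemma 1, the means of $\tau_3$ under $P_d$ and $P_{d'}$ differ by $(1+o(1))\sigma$. Its fluctuations are asymptotically standard normal under both. Thresholding at the midpoint gives $\mathrm{TV}\ge2\Phi(\sigma/2)-1-o(1)$, which suffices unless $\sigma\to0$.

If $\sigma\to0$, take $F=\mathbf 1\{\tau_3>\mathbb E_d\tau_3\}$. Then $\operatorname{Cov}_m(F,\tau_3)\to\varphi(0)$ uniformly for $d\le m<d'$. Summing Theorem 3 gives $\mathbb E_dF-\mathbb E_{d'}F=(1+o(1))\varphi(0)\sigma$. This is the claimed value.

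*Upper bound.* Let $J=\varphi\circ\Phi^{-1}$ be the Gaussian isoperimetric function. For a standard normal $\zeta$ and any event $\mathcal A$, we have $|\mathbb E\zeta\mathbf 1_{\mathcal A}|\le J(\mathbb P(\mathcal A))$. By Lemma 1, $\tau_3-\mathbb E_m\tau_3$ can be coupled with $\zeta$ at $L^1$ distance $o(1)$. So for any set of graphs $\mathcal A$, Theorem 3 shows that the numbers $x_m=P_m(\mathcal A)$ satisfy
$$|x_m-x_{m+1}|\le\sigma_m\big(J(x_m)+o(1)\big).$$
If $\sigma\to0$, sum this using $J\le\varphi(0)$. If $\sigma\to\infty$, there is nothing to prove.

Otherwise, fix $\eta>0$. Since $\sup_{m\ge d}\sigma_m\to0$ and $J$ is uniformly continuous, for large $n$ we have
$$\Big|\int_{x_m}^{x_{m+1}}\frac{ds}{J(s)+\eta}\Big|\le\sigma_m\qquad\text{for all }m\ge d.$$
Sum over $m$, pass to subsequential limits $x,x'$ of $x_d,x_{d'}$, and let $\eta\to0$. This gives $|\int_x^{x'}ds/J(s)|\le\lim\sigma$. Since $1/J=(\Phi^{-1})'$, it follows that $|x-x'|\le2\Phi(\frac12\lim\sigma)-1$. Taking for $\mathcal A$ a set that attains the total variation distance completes the proof. ∎

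## Appendix: Removing the logarithms in the dense regime

We prove Theorem 3 for fixed $p$ and $d\gg n$. Constants may depend on $p$. By case (a), we may assume that $d\le n^2$.

Let $M$ now denote the Gram matrix of the latent points with its diagonal set to zero. In dimension $d$, its law $\mu$ has density proportional to $\det(I+M)^a$, where $a=(d-n-1)/2$. Put $\kappa=t_{p,d+1}/t_{p,d}$ if $p\ne1/2$, and $\kappa=\sqrt{d/(d+1)}$ if $p=1/2$. By (3), $\kappa=1-\frac1{2d}+O(B^4/d^2)$.

In dimension $d+1$, the law $\mu'$ of $M/\kappa$ has density proportional to $\det(I+\kappa M)^{a+1/2}$. Thresholding the entries at $t_{p,d}$ maps $\mu$ to $P_d$ and $\mu'$ to $P_{d+1}$.

The convex set $\{\|M\|_{\mathrm{op}}\le C\sqrt{n/d}\}$ has probability $1-O(e^{-n})$ under both laws [19, Theorem 5.58]. Condition both on this set, which has a negligible effect. The potential of $\mu$ then has Hessian at least $cd\,I$. So a function with Frobenius Lipschitz constant $1$ is subgaussian at scale $O(d^{-1/2})$ [13].

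Up to an additive constant, $\log(d\mu/d\mu')=\operatorname{Tr}\ell(M)$, where
$$\ell(x)=a\log(1+x)-(a+\tfrac12)\log(1+\kappa x).$$
We have $\ell''(0)=O(n/d)$, $\ell'''(0)=\frac12+O(n/d)$, and $\ell''''=O(1)$ on $[-\frac12,\frac12]$. Also $\operatorname{Tr}M=0$. Hence $\operatorname{Tr}\ell(M)$ has Lipschitz constant $O(n^{3/2}/d)$, and $\operatorname{Tr}\ell(M)-\frac1{12}\operatorname{Tr}M^3$ has Lipschitz constant $O(n^2/d^{3/2})$. They are therefore subgaussian at scales $O(\sigma_d)$ and $o(\sigma_d)$, respectively. Linearizing the likelihood ratio gives, uniformly for $|F|\le1$,
$$\mathbb E_dF-\mathbb E_{d+1}F=\frac1{2d^{3/2}}\operatorname{Cov}_d\Big(F,\sum_{i<j<l}W_{ij}W_{il}W_{jl}\Big)+o(\sigma_d).$$

It remains to show, in the notation of Section 4.1, that $\operatorname{Cov}_d(F,S(k))=o(1)$ for
$$k=W_{12}W_{13}W_{23}-\beta^3(p(1-p))^{-3/2}\chi.$$
We have $\mathbb E[W_{12}W_{13}W_{23}\mid X_1,X_2]=W_{12}^2/\sqrt d$. Together with (5), this gives $\operatorname{Var}S(k-k^\circ)=O(n/d)$ and $\|k-k^\circ\|_2=o(1)$. If the $W_{ij}$ were independent standard normals thresholded at $z_p$, then $\hat k$ would vanish. So (2) gives $\|\hat k\|_2=o(1)$. Also $\|k\|_4=O(1)$, and the cells of $G_T$ have probabilities bounded below.

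By (13) with $Z=k^\circ$, and by (14), it now suffices to show that $(W_{12},W_{13},W_{23})$ is asymptotically independent, in total variation, of all other inner products among $2n$ points. Condition on $X_4,\dots,X_{2n}$ and on the projections of $X_1,X_2,X_3$ onto their span. This fixes all the other inner products. The triple is then obtained from a vector of density $f^{(3)}_{d-2n+3}$ by scaling each coordinate by $1+o(1)$ and shifting it by $O(\sqrt{n/d})$, in probability. By (2), its conditional law tends in total variation to the standard normal law on $\mathbb R^3$. ∎
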